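# Taylor's conjecture is false, and uncountably chromatic graphs are superlinearly far from bipartite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a graph of size and chromatic number $2^{\aleph_0}$ such that no graph with the same finite subgraphs has larger chromatic number. We also construct such a graph with chromatic number $\aleph_1$. This refutes Taylor's conjecture, previously known only to be consistently false. We then answer a question of Erdős, Hajnal and Szemerédi: in no uncountably chromatic graph can all $n$-vertex subgraphs be made bipartite by deleting $O(n)$ edges.

## 1. Introduction

We work in ZFC and write $\mathfrak c=2^{\aleph_0}$. Subgraphs need not be induced.

### Taylor's conjecture

Write $Y\preceq X$ if every finite subgraph of $Y$ is isomorphic to a subgraph of $X$. Let $\tau$ be the least cardinal such that, whenever $\chi(X)\ge\tau$, there are graphs $Y\preceq X$ of arbitrarily large chromatic number. It exists because there are only $\mathfrak c$ families of finite graphs, up to isomorphism.

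Taylor [13, Problem 1.14] asked for the value of $\tau$. *Taylor's conjecture* states that $\tau=\aleph_1$; see [3, 8]. Some formulations require $X$ and $Y$ to have the same finite subgraphs, or to be elementarily equivalent. Both requirements imply $Y\preceq X$, so our counterexamples apply to those formulations too.

The best previous results are as follows.

- Hajnal and Komjáth [5] refuted a stronger conjecture concerning shift graphs. Halevi, Kaplan and Shelah [6] proved that stronger conjecture for $\omega$-stable graphs.
- Komjáth and Shelah [8, Theorem 3] forced a graph $X$ with $|X|=\chi(X)=\aleph_1$ such that $Y\preceq X$ implies $\chi(Y)\le\aleph_2$. Thus Taylor's conjecture is consistently false.
- They also proved that $\tau\le\aleph_2$ is consistent [8, Theorem 4].
- Lambie-Hanson [9] constructed in ZFC graphs of size $2^{\aleph_1}$ and chromatic number $\aleph_1$ whose finite subgraphs have arbitrarily slowly growing chromatic numbers. He asked whether such graphs can have arbitrarily large chromatic number. Examples of size $\aleph_1$ were obtained from $\diamondsuit$ or by forcing [8, 9, 10].

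**Theorem 1.**

(a) *There is a graph $X$ with $|X|=\chi(X)=\mathfrak c$ such that every $Y\preceq X$ has $\chi(Y)\le\mathfrak c$.*

(b) *There is a graph $X'$ with $|X'|=\mathfrak c$ and $\chi(X')=\aleph_1$ such that every $Y\preceq X'$ has $\chi(Y)\le\aleph_1$.*

*Given $f:\mathbb N\to\mathbb N$, both graphs can be chosen so that, for all $k\ge3$, every subgraph of chromatic number at least $k$ has at least $f(k)$ vertices.*

Consequently **Taylor's conjecture is false, and $\tau\ge\mathfrak c^+$.** This bound is attained in the model of [8, Theorem 4], so ZFC cannot prove $\tau>\mathfrak c^+$. The weakened conjecture $\tau=\aleph_2$ implies the continuum hypothesis, and is therefore independent of ZFC.

The last assertion of the theorem raises the chromatic number in Lambie-Hanson's theorem from $\aleph_1$ to $\mathfrak c$, and lowers the size from $2^{\aleph_1}$ to $\mathfrak c$.

### Almost bipartite graphs

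Let $h_G(n)$ be the least integer such that every $n$-vertex subgraph of $G$ can be made bipartite by deleting at most $h_G(n)$ edges.

If $\chi(G)>\aleph_0$, then $G$ contains infinitely many disjoint odd cycles of one length, so $h_G(n)=\Omega(n)$. Erdős, Hajnal and Szemerédi [4] gave uncountably chromatic graphs with $h_G(n)=O(n^{3/2})$. The question remained whether $h_G(n)=O(n)$ is possible; see [1, 4]. To my knowledge, no superlinear lower bound was known.

**Theorem 2.** *If $\chi(G)>\aleph_0$, then for every $K$ there is a nonempty finite subgraph $H$ of $G$ containing at least $K|V(H)|$ pairwise edge-disjoint odd cycles. Moreover,*
$$h_G(n)/n\longrightarrow\infty .$$

No uniform rate of divergence is possible. This is implicit in the construction of [9], and we prove it in §3.4.

### Method and credits

The amalgamation for Theorem 2 is adapted from, and the proof of Theorem 1 resembles, Shelah's proof that the pair $(\aleph_n,\aleph_0)$ may fail countable compactness [12]. He arranges finite patterns by girth into families $\Gamma_0\supseteq\Gamma_1\supseteq\cdots$. By amalgamating copies over closed roots, he shows that every colouring realizes a pattern from some $\Gamma_n$, with $n$ depending on the colouring. Compactness, however, would pass to $\bigcap_n\Gamma_n=\emptyset$.

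For Theorem 1 we arrange edges by odd girth. Every colouring with few colours is defeated at some finite level, while the limit level supplied by compactness has no odd cycles. For Theorem 2 we carry out iterated amalgamation over closed roots inside the given graph. Neither proof uses forcing.

The interlacing relations below are the Specker graphs of Erdős and Hajnal [2]. Edge decompositions with increasing odd girth occur in [8, 9], and the use of consecutive blocks follows [9]. Lemma 5 also applies to Lambie-Hanson's graph, which already refutes $\tau=\aleph_1$; this appears not to have been observed. Joó [7] has a related construction of size $\mathfrak c$ for digraphs. Lemma 6 adapts the well-ordering device in Rudin's proof that metric spaces are paracompact [11].

We repeatedly use two elementary facts. A closed walk with an odd number of edges contains an odd cycle. If $G$ is the union of graphs $G_i$ on the same vertex set, then $\chi(G)\le\prod_i\chi(G_i)$.

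## 2. Proof of Theorem 1

### 2.1. Interlacing sequences

For $s\ge1$ put $n(s)=3s^2+2s+1$. For strictly increasing $n(s)$-tuples $a,b$ of ordinals, indexed from $0$, write $a\to_s b$ if
$$a_{i+s}<b_i\qquad\text{and}\qquad b_i<a_{i+s+1},$$
each inequality being required whenever its indices are in range.

**Lemma 3.** *The undirected graph defined by $\to_s$ has no closed walk of odd length at most $2s+1$.*

*Proof.* Suppose $a^0,\dots,a^m=a^0$ is such a walk. Call step $k$ *forward* if $a^k\to_s a^{k+1}$, and *backward* if $a^{k+1}\to_s a^k$. Let there be $p$ forward and $q$ backward steps. Reversing the walk if necessary, assume $p>q$. Then $q\le s$.

Put $i_0=s(2s+1)$. Put $i_{k+1}=i_k-s$ at a forward step, and $i_{k+1}=i_k+s+1$ at a backward step. All these indices lie between $0$ and $3s^2+2s$. At every step we have $a^k_{i_k}<a^{k+1}_{i_{k+1}}$, so $a^0_{i_0}<a^0_{i_m}$. But
$$i_m-i_0=q-s(p-q)\le0,$$
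which contradicts the fact that $a^0$ is increasing. ∎

Fix integers $1\le s_0<s_1<\cdots$. Split $\omega$ into consecutive intervals $I_0,I_1,\dots$ with $|I_j|=n(s_j)$, and put $N_j=|I_0|+\dots+|I_j|$. For increasing sequences $a,b$ of length at least $N_j$, write
$$a\Rightarrow_j b\quad\text{if}\quad (a\restriction I_k)\to_{s_k}(b\restriction I_k)\ \text{ for every }k\le j .$$
Here each restriction is reindexed from $0$. The relation depends only on the first $N_j$ entries.

Let $\operatorname{Inc}(\lambda)$ be the set of strictly increasing $\omega$-sequences of ordinals below $\lambda$.

Suppose $\lambda$ is regular and uncountable. For a set $A$ of increasing $n$-tuples from $\lambda$, its *section* at a sequence $\sigma$ is $A_\sigma=\{\nu:\sigma^\frown\nu\in A\}$. Define *large* by induction on $n$:

- For $n=0$, large means nonempty.
- For $n>0$, $A$ is large if $A_{\langle\alpha\rangle}$ is large for unboundedly many $\alpha<\lambda$.

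A set that is not large is *small*.

**Lemma 4.**

(a) *Given fewer than $\lambda$ small sets, of any finite arities, some $a\in\operatorname{Inc}(\lambda)$ has no initial segment in any of them.*

(b) *If $A,B$ are large sets of $N_j$-tuples, there are $u\in A$ and $v\in B$ with $u\Rightarrow_j v$.*

*Proof.* (a) Choose $a_0<a_1<\cdots$ so that $A_{a\restriction i}$ is small for every given $A$ of arity at least $i$. At each step, each $A$ excludes only a bounded set of choices. Regularity therefore lets us continue. If $A$ has arity $n$, smallness of $A_{a\restriction n}$ means that $a\restriction n\notin A$.

(b) Order the $2N_j$ entries to be chosen as follows. Earlier blocks precede later blocks. Within block $I_k$, put the $i$-th entry of $u$ at position $i$, and the $i$-th entry of $v$ at position $i+s_k+\frac12$.

Choose the entries in this order, each above all previous choices, keeping the current sections of $A$ and $B$ large. At each step there are unboundedly many admissible choices. The resulting tuples belong to $A$ and $B$ and satisfy $u\Rightarrow_j v$. ∎

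### 2.2. The compactness step

A *stratification* of a graph assigns a level $j<\omega$ to each edge so that, for every $j$, the edges of level at least $j$ contain no odd cycle of length at most $2s_j+1$.

By Lemma 3, applied to the block $I_j$, the following condition guarantees a stratification:

> $(*)$ Each vertex $x$ carries an increasing $\omega$-sequence $a^x$, and every edge $xy$ of level $j$ satisfies $a^x\Rightarrow_j a^y$ or $a^y\Rightarrow_j a^x$.

**Lemma 5.** *Suppose $X$ has a stratification and $Y\preceq X$.*

(a) *If every level of $X$ is bipartite, then $\chi(Y)\le\mathfrak c$.*

(b) *If every level of $X$ is a forest, then $\chi(Y)\le\aleph_1$.*

*Proof.* Give $\omega+1$ its compact order topology. Consider the following requirements on a labelling in $(\omega+1)^{E(Y)}$, one for each indicated $j<\omega$ and cycle $C$ of $Y$.

1. If $C$ is odd and has length at most $2s_j+1$, then some edge of $C$ has label less than $j$.
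2. The edges of $C$ do not all have label $j$. In case (a) we require this for odd $C$, and in case (b) for all $C$.

Each requirement defines a closed set, since every $j<\omega$ is isolated in $\omega+1$. Any finitely many requirements involve only a finite subgraph of $Y$. We can satisfy them by embedding that subgraph in $X$ and copying the levels. By compactness, one labelling satisfies all the requirements.

By requirement 1, the edges labelled $\omega$ contain no odd cycle, so they form a bipartite graph.

In case (a), $Y$ is therefore a union of countably many bipartite graphs. Hence $\chi(Y)\le2^{\aleph_0}$.

In case (b), $Y$ is the union of one bipartite graph and countably many forests. It remains to recall why a countable union of forests has chromatic number at most $\aleph_1$.

Orient each tree towards a root. In the union, every vertex has countably many out-neighbours. Enumerate the vertices as $v_\alpha$. Let $W_\alpha$ consist of the vertices reachable by a directed path, possibly trivial, from $v_\alpha$ but from no earlier $v_\beta$. These sets are countable and partition the vertices.

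An edge between $W_\alpha$ and an earlier $W_\beta$ must be directed out of $W_\alpha$. Listing the sets $W_\alpha$ in order thus gives a well-order in which each vertex has countably many earlier neighbours. Greedy colouring uses at most $\aleph_1$ colours. ∎

### 2.3. The graph $X$

The vertex set of $X$ is $2^\omega\times\operatorname{Inc}(\mathfrak c)$, which has size $\mathfrak c$. For distinct $r,r'\in2^\omega$, let $\Delta(r,r')$ be the first coordinate at which they differ.

Join $(r,a)$ and $(r',b)$ by an edge of level $j$ if $r\ne r'$, $\Delta(r,r')=j$, and either $a\Rightarrow_j b$ or $b\Rightarrow_j a$.

Condition $(*)$ holds. Level $j$ is bipartite, since $(r,a)\mapsto r(j)$ colours it properly. By Lemma 5, every $Y\preceq X$ has $\chi(Y)\le\mathfrak c$.

To prove $\chi(X)\ge\mathfrak c$, let $c:V(X)\to\kappa$, where $\aleph_0\le\kappa<\mathfrak c$. Put $\lambda=\kappa^+\le\mathfrak c$. For $\xi<\kappa$, $j<\omega$ and a binary sequence $\sigma$ of length $j+1$, let
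$$A(\xi,\sigma)=\{a\restriction N_j:\ a\in\operatorname{Inc}(\lambda)\text{ and }c(r,a)=\xi\text{ for some }r\supset\sigma\}.$$
There are at most $\kappa$ such sets. By Lemma 4(a), choose $a\in\operatorname{Inc}(\lambda)$ with no initial segment in any of the small ones.

Since $\kappa<\mathfrak c$, there are $r\ne r'$ with $c(r,a)=c(r',a)$. Call this colour $\xi$, and put
$$j=\Delta(r,r'),\qquad \sigma=r\restriction(j+1),\qquad \sigma'=r'\restriction(j+1).$$
Both $A(\xi,\sigma)$ and $A(\xi,\sigma')$ contain $a\restriction N_j$, so both are large.

Lemma 4(b) now gives vertices $(r_1,b_1)$ and $(r_2,b_2)$ of colour $\xi$ with $r_1\supset\sigma$, $r_2\supset\sigma'$ and $b_1\Rightarrow_j b_2$. As $\Delta(r_1,r_2)=j$, these vertices are adjacent. So $c$ is not proper. This proves Theorem 1(a).

### 2.4. The graph $X'$

By recursion on $\alpha<\omega_1$, let $V_\alpha$ consist of all triples $x=(\alpha,a^x,g^x)$ such that:

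- $a^x\in\operatorname{Inc}(\omega_1)$;
- $g^x$ is a partial function from $\omega$ to $\bigcup_{\beta<\alpha}V_\beta$;
- if $g^x(j)=y$, then $a^x\Rightarrow_j a^y$.

The vertex set of $X'$ is $\bigcup_{\alpha<\omega_1}V_\alpha$. By induction each $V_\alpha$ has size $\mathfrak c$, so $|X'|=\mathfrak c$. Join $x$ to every $y$ in the range of $g^x$. The level of this edge is the least $j$ with $g^x(j)=y$.

Condition $(*)$ holds. Each level is a forest: on any cycle, a vertex $x$ with the largest first coordinate has both its neighbours in the range of $g^x$, and the two corresponding edges have different levels. By Lemma 5, every $Y\preceq X'$, including $X'$ itself, has $\chi(Y)\le\aleph_1$.

Now let $c:V(X')\to\omega$. Define
$$A_j=\{a^x\restriction N_j:c(x)=j\},\qquad B_j=\{u\in A_j:\text{no }v\in A_j\text{ satisfies }u\Rightarrow_j v\}.$$
By Lemma 4(b), with $\lambda=\omega_1$, each $B_j$ is small. By Lemma 4(a), choose $a\in\operatorname{Inc}(\omega_1)$ with $a\restriction N_j\notin B_j$ for all $j$.

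For every $j$ with $a\restriction N_j\in A_j$, we can then choose a vertex $g(j)$ of colour $j$ such that $a\Rightarrow_j a^{g(j)}$. For sufficiently large $\alpha<\omega_1$, the triple $x=(\alpha,a,g)$ is a vertex.

Let $j=c(x)$. Then $a\restriction N_j\in A_j$, so $g(j)$ is defined and is a neighbour of $x$ of colour $j$. Thus $c$ is not proper, which proves Theorem 1(b).

### 2.5. Growth of finite chromatic numbers

In either graph, consider a subgraph with at most $2s_j+1$ vertices. Its edges of level at least $j$ form a bipartite graph, as does each of the $j$ lower levels. Its chromatic number is therefore at most $2^{j+1}$.

Choose $s_j\ge\max\{f(k):k\le2^{j+2}\}$. Given $k\ge3$, take $j$ with $2^{j+1}<k\le2^{j+2}$. A subgraph of chromatic number at least $k$ then has more than $2s_j+1\ge f(k)$ vertices. This completes the proof of Theorem 1. ∎

## 3. Proof of Theorem 2

We first find a weighted packing of odd cycles. We then remove the weights by amalgamation.

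### 3.1. A weighted packing

In an oriented graph, the words *cycle*, *walk* and *chromatic number* will refer to the underlying undirected graph.

**Lemma 6.** *Let $D$ be an uncountably chromatic oriented graph, and let $K\ge1$ be an integer. There are a nonempty finite set $S\subseteq V(D)$, a list $C_1,\dots,C_m$ of odd cycles in $D[S]$ with repetitions allowed, and integers $u_x\ge0$ for $x\in S$, with sum $u$, such that:*

- *$u\ge|S|$ and $m\ge Ku$;*
- *each arc $x\to y$ of $D[S]$ lies on $C_i$ for at most $u_x$ indices $i$.*

*Proof.* We claim that there is no assignment $\ell$ of lengths in $[0,K]$ to the arcs satisfying both
$$\sum_{y:\,x\to y}\ell(xy)\le K\quad\text{for every vertex }x,\tag{1}$$
$$\ell(C)\ge1\quad\text{for every odd cycle }C.\tag{2}$$

Suppose there is, and well-order the vertices. For each $x$, let $a(x)$ be the least vertex from which there is a walk to $x$ of $\ell$-length less than $1/2$. The trivial walk is allowed. Fix such a walk $P_x$ and a positive integer $n(x)$ with
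$$\ell(P_x)+1/n(x)<1/2 .$$
Partition the vertices into countably many classes according to $n(x)$ and the parity of the number of edges of $P_x$.

Suppose $x,y$ are adjacent, lie in the same class with $n(x)=n(y)=n$, and satisfy $\ell(xy)<1/n$. Extending $P_x$ by $xy$ shows that $a(y)\le a(x)$. By symmetry, $a(x)=a(y)$. Then $P_x$, the edge $xy$ and the reverse of $P_y$ form a closed walk with an odd number of edges and $\ell$-length less than $1$. This contradicts (2).

So every arc within this class has length at least $1/n$. By (1), each vertex has at most $Kn$ out-neighbours in its class. Every finite subgraph of the class is therefore $2Kn$-degenerate. By the de Bruijn–Erdős theorem, the class is $(2Kn+1)$-colourable. Hence $\chi(D)\le\aleph_0$, a contradiction. This proves the claim.

Conditions (1) and (2) are closed in the compact space $[0,K]^{E(D)}$. Thus there is a finite family $\mathcal C$ of odd cycles such that (1), together with (2) for $C\in\mathcal C$, has no solution. Let $S$ be the set of vertices of these cycles.

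The corresponding finite system on the arcs of $D[S]$ has no nonnegative solution, since a solution could be extended by zero. By Farkas' lemma, there are nonnegative rationals $\mu_C$ for $C\in\mathcal C$ and $u_x$ for $x\in S$ such that
$$\sum_{C\ni xy}\mu_C\le u_x\ \text{ for each arc }x\to y\text{ of }D[S],\qquad \sum_C\mu_C>K\sum_xu_x .$$
Some $\mu_C$ is positive, so some $u_x$ is positive. Scale all these numbers so that they are integers and $\sum_xu_x\ge|S|$. Finally, list each $C$ exactly $\mu_C$ times. ∎

### 3.2. Amalgamation over closed roots

Let $\chi(G)>\aleph_0$. To prove the first assertion of Theorem 2, we may pass to an uncountably chromatic subgraph of least cardinality. So assume that $V(G)$ is an uncountable cardinal $\lambda$, and that every subgraph of size less than $\lambda$ is countably chromatic.

For a sufficiently large regular $\theta$, take a continuous increasing chain $(M_\alpha)_{\alpha<\lambda}$ of elementary submodels of $H(\theta)$ with
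$$G\in M_0,\qquad \alpha\subseteq M_\alpha,\qquad |M_\alpha|=|\alpha|+\aleph_0 .$$
Since the cardinal $|M_\alpha|$ is a subset of $M_\alpha$, every element of $M_\alpha$ of size at most $|M_\alpha|$ is a subset of $M_\alpha$.

The *rank* $\rho(v)$ of a vertex is the least $\alpha$ with $v\in M_\alpha$. It is zero or a successor ordinal.

**Lemma 7.** *Let $\alpha<\lambda$ be a successor ordinal. Let $R,U$ be finite vertex sets with $U\neq\emptyset$, $\rho<\alpha$ on $R$, and $\rho\ge\alpha$ on $U$. There are injective homomorphisms $\varphi_n:G[R\cup U]\to G$, for $n<\omega$, fixing $R$ pointwise, such that the sets $\varphi_n(U)$ are pairwise disjoint and consist of vertices of rank at least $\alpha$.*

*Proof.* Write $\alpha=\beta+1$. Consider all sets $\varphi(U)$, where $\varphi:G[R\cup U]\to G$ is an injective homomorphism fixing $R$ pointwise. This family is definable from $G$, the elements of $R$ and a finite graph pattern. It therefore belongs to $M_\beta$. Choose a maximal pairwise disjoint subfamily $\mathcal D\in M_\beta$.

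If $|\mathcal D|\le|M_\beta|$, then $\bigcup\mathcal D\subseteq M_\beta$. We could then add $U$ to $\mathcal D$, contradicting maximality. Hence $|\mathcal D|>|M_\beta|$, and infinitely many members of $\mathcal D$ are disjoint from $M_\beta$. ∎

Write $[t]=\{1,\dots,t\}$. For $\eta=(\eta_1,\dots,\eta_k)$, write $\eta\restriction i=(\eta_1,\dots,\eta_i)$.

**Lemma 8.** *Let $\alpha_1<\dots<\alpha_k<\lambda$ be successor ordinals, and put*
$$d(v)=|\{i:\alpha_i\le\rho(v)\}| .$$
*For every finite $F\subseteq V(G)$ and every $t\ge1$, there are homomorphisms $e_\eta:G[F]\to G$, for $\eta\in[t]^k$, such that*
$$e_\eta(v)=e_\nu(w)\iff v=w\ \text{ and }\ \eta\restriction d(v)=\nu\restriction d(v).\tag{3}$$

*Proof.* By downward induction on $i=k,\dots,0$, we construct homomorphisms $e_\sigma:G[F]\to G$, indexed by $\sigma=(\sigma_{i+1},\dots,\sigma_k)\in[t]^{k-i}$, with two properties:

- $e_\sigma(v)=v$ if $d(v)\le i$, and $d(e_\sigma(v))>i$ if $d(v)>i$;
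- $e_\sigma(v)=e_{\sigma'}(w)$ exactly when $v=w$ and $\sigma_j=\sigma'_j$ for all $j$ with $i<j\le d(v)$.

For $i=k$, take the inclusion map. Given the maps for some $i\ge1$, put
$$R=\{v\in F:d(v)<i\},\qquad U=\{e_\sigma(v):v\in F,\ d(v)\ge i,\ \sigma\in[t]^{k-i}\}.$$
Apply Lemma 7 with $\alpha=\alpha_i$. If $U$ is empty, let every $\varphi_n$ be the inclusion map instead. For $n\in[t]$, define $e_{n^\frown\sigma}=\varphi_n\circ e_\sigma$.

The maps $\varphi_n$ are injective and fix $R$. They send $U$ to pairwise disjoint sets on which $d\ge i$. Hence both properties hold for $i-1$. At $i=0$ we obtain (3). ∎

### 3.3. Removing the weights

Define an oriented graph $D$ on $V(G)$ by putting $x\to y$ when $xy\in E(G)$, $\rho(y)<\rho(x)$, and $x$ has infinitely many neighbours of smaller rank.

The remaining edges of $G$ are of two kinds.

- Edges between vertices of equal rank form a countably chromatic graph, since each rank class has size less than $\lambda$.
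- Edges whose higher-ranked end has finitely many neighbours of smaller rank also form a countably chromatic graph, by greedy colouring in order of rank.

It follows that $\chi(D)>\aleph_0$.

Fix an integer $K\ge1$ and apply Lemma 6 to $D$ with $3K$ in place of $K$. We obtain $S$, cycles $C_1,\dots,C_m$ and integers $u_x$ with $m\ge3Ku$ and $u\ge|S|$. Put
$$P=\{(i,x,y):x\to y\text{ is an arc of }C_i\},\qquad t=|P| .$$
For each $p=(i,x,y)\in P$, choose $q(p)\in[u_x]$ so that different cycle indices $i$ receive different values for the same arc $x\to y$. Lemma 6 permits this.

Let $T$ be the set of tails $x$ of these arcs. Let $\alpha_1<\dots<\alpha_k$ be their distinct ranks. These ranks are nonzero, so they are successors. Define $d$ as in Lemma 8. For $x\in T$ we have $d(x)\ge1$, and every vertex $z$ of smaller rank has $d(z)<d(x)$.

**Auxiliary vertices.** For every $p=(i,x,y)\in P$ and $\sigma\in[t]^{k-d(x)}$, choose a neighbour $z(p,\sigma)$ of $x$ of smaller rank. Each $x\in T$ has infinitely many such neighbours, so we may choose all these vertices distinct and outside $S$. Let $Z$ be their set.

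For $x\in T$, let $R_x$ be the set of neighbours of $x$ in $S\cup Z$ of smaller rank. Lemma 7, with $U=\{x\}$, shows that $R_x$ has infinitely many common neighbours of rank at least $\rho(x)$. Choose such common neighbours
$$c(x,q,\sigma)\qquad\bigl(x\in T,\ q\in[u_x],\ \sigma\in[t]^{k-d(x)}\bigr),$$
all distinct and outside $S\cup Z$. Let $Q$ be their set.

Apply Lemma 8 to $F=S\cup Z\cup Q$ and $t$.

**The closed walks.** For $\eta\in[t]^k$ and $x\in T$, put $\eta^x=(\eta_{d(x)+1},\dots,\eta_k)$. Given $i\in[m]$ and $\eta$, replace each arc $x\to y$ of $C_i$, with $p=(i,x,y)$, by the three-edge path
$$e_\eta(x),\quad e_\eta\bigl(z(p,\eta^x)\bigr),\quad e_\eta\bigl(c(x,q(p),\eta^x)\bigr),\quad e_\eta(y).\tag{4}$$
This is a path in $G$ because $z(p,\eta^x)$ and $y$ both belong to $R_x$. We obtain a closed walk $W(i,\eta)$ with $3|C_i|$ edges, an odd number. Let $H$ be the union of these $mt^k$ walks.

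**Different walks share no edge.** By (3), a vertex $e_\eta(v)$ determines both $v$ and $\eta\restriction d(v)$. Since $S,Z,Q$ are disjoint, an edge of $H$ determines which of the three positions in (4) it occupies.

Also, $d(c(x,q,\eta^x))\ge d(x)$. The vertex $e_\eta(c(x,q,\eta^x))$ therefore determines $x$, $q$, $\eta^x$ and $\eta\restriction d(x)$, and hence all of $\eta$. Now consider the three positions.

- The first edge determines $p$ and $\eta^x$ from its $Z$-end, and $\eta\restriction d(x)$ from its $S$-end.
- The second edge determines $p$ from its $Z$-end, and $\eta$ from its $Q$-end.
- The third edge determines $\eta$, $x$, $y$ and $q(p)$. By the choice of $q$, it also determines $i$.

In each case the edge determines $(i,\eta)$. Choosing an odd cycle in each walk gives $mt^k$ pairwise edge-disjoint odd cycles in $H$.

**Counting vertices.** There are at most $|S|t^k\le ut^k$ images of vertices of $S$.

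For each $\eta$, the walks use images of at most $u$ vertices of $Q$, namely the vertices $c(x,q,\eta^x)$. These contribute at most $ut^k$ vertices in total.

Finally, fix $p=(i,x,y)$. The vertex $e_\eta(z(p,\eta^x))$ does not depend on the coordinate $\eta_{d(x)}$. Indeed, $\eta^x$ involves only later coordinates. Once $z=z(p,\eta^x)$ is fixed, (3) shows that $e_\eta(z)$ involves only earlier coordinates, since $d(z)<d(x)$. So the images of vertices of $Z$ contribute at most
$$|P|\,t^{k-1}=t^k\le ut^k$$
vertices.

Thus $|V(H)|\le3ut^k$, while $H$ contains
$$mt^k\ge3Kut^k\ge K|V(H)|$$
pairwise edge-disjoint odd cycles. This proves the first assertion of Theorem 2.

**The limit.** Return to an arbitrary uncountably chromatic $G$, and fix $K$. Take a maximal family of pairwise vertex-disjoint subgraphs $H$ as in the first assertion. The family is uncountable, since deleting countably many vertices leaves an uncountably chromatic graph.

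Infinitely many members of the family therefore have the same number $N$ of vertices. Taking $\lfloor n/N\rfloor$ of them, and adding vertices if necessary, gives
$$h_G(n)\ge KN\lfloor n/N\rfloor\ge K(n-N).$$
Hence $\liminf h_G(n)/n\ge K$. Since $K$ was arbitrary, Theorem 2 follows. ∎

### 3.4. The divergence can be arbitrarily slow

Let $f:\mathbb N\to\mathbb N$ tend to infinity. Choose the sequence $(s_j)$ so that $f(n)\ge j+1$ whenever $n>2s_j+1$, and form the graph $X'$ of §2.4.

Given an $n$-vertex subgraph, let $j$ be least with $n\le2s_j+1$. Then $j\le f(n)$. Delete the levels below $j$. Each is a forest, so this removes at most $jn$ edges, and what remains is bipartite. Thus
$$\chi(X')=\aleph_1\qquad\text{and}\qquad h_{X'}(n)\le nf(n)\ \text{ for all }n .$$

## 4. Remaining questions

We have shown that $\tau\ge\mathfrak c^+$, and equality is consistent by [8]. We do not determine whether ZFC proves $\tau=\mathfrak c^+$. Our counterexamples have $\mathfrak c$ vertices, and we leave open whether ZFC provides one with $\aleph_1$ vertices.
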